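\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Lm}{{\Omega^*}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Free boundaries in optimal partial transport]{A short proof of free boundary regularity in optimal partial transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Chen and Liu on higher regularity of the free boundary in optimal partial transport between convex domains. The proof does not need the domains to be far apart. For arbitrary separated convex domains and continuous densities, the free boundary is $C^{1,\beta}$ for all $\beta<1$. It is $C^{2,\alpha}$ when the densities are $C^\alpha$ and the target is $C^{1,\alpha}$, and it is smooth when these data are smooth.
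\end{abstract}

\maketitle

\section{Introduction}

Let $\Om,\Lm\subset\R^n$, $n\ge2$, be bounded convex domains separated by a hyperplane, carrying positive densities $f$ and $g$. Fix a mass
\begin{equation}\label{mass}
0<m\le\min\Big\{\int_\Om f,\ \int_\Lm g\Big\}.
\end{equation}
In optimal partial transport one minimises $\int|x-y|^2\,d\gamma$ over the nonnegative measures $\gamma$ on $\Om\times\Lm$ of total mass $m$ whose marginals are at most $f$ and $g$. Caffarelli and McCann \cite{CM} proved that the minimiser is unique. It moves all the mass of an open set $U\subset\Om$ onto an open set $V\subset\Lm$ by the gradient of a convex function, and leaves the rest in place. The hypersurface $\F=\p U\cap\Om$ is the \emph{free boundary}.

For strictly convex domains, $\F$ is $C^{1,\alpha}$ for some $\alpha>0$ by \cite{CM}. Overlapping domains were studied by Figalli \cite{F1} and Indrei \cite{I}. Higher regularity is harder because $U$ need not be convex, so the boundary theory of \cite{C96,CLW1} does not apply to it.

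The first higher regularity result is the main theorem of Chen and Liu \cite[Theorem 1.2]{CL}. For convex $C^{1,1}$ domains that are sufficiently far apart, it says that $\F$ is $C^{1,\beta}$, $C^{2,\alpha}$ or $C^\infty$ when the densities are continuous, the densities are $C^\alpha$, or all the data are smooth, respectively. Their proof perturbs a limit problem with flat free boundaries, and builds on the global regularity theory of \cite{CLW1} and the $\eps$-regularity theory of \cite{CF}. Chen, Liu and Wang \cite{CLW2} then treated uniformly convex $C^2$ domains at any positive distance, by a blow-up analysis at points where obliqueness might fail. The following statement contains both results.

\begin{theorem}\label{main}
Let $\Om,\Lm$ be bounded convex domains separated by a hyperplane, let $f\in C(\overline\Om)$ and $g\in C(\overline\Lm)$ be positive, and let $m$ satisfy \eqref{mass}.

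\noindent $i)$ The free boundary $\F$ is $C^{1,\beta}$ for every $\beta\in(0,1)$.

\noindent $ii)$ If $f\in C^\alpha(\overline\Om)$, $g\in C^\alpha(\overline\Lm)$ and $\p\Lm\in C^{1,\alpha}$ for some $\alpha\in(0,1)$, then $\F$ is $C^{2,\alpha}$.

\noindent $iii)$ If $f$, $g$ and $\p\Lm$ are $C^\infty$, then $\F$ is $C^\infty$.
\end{theorem}

As in \cite{CL,CLW2}, the regularity is local in $\Om$. Exchanging the domains gives the same theorem for $\p V\cap\Lm$.

The proof starts from the observation that $\Om\setminus U$ fills a vanishing proportion of the small sub-level sets of the potential at a point of $\F$. Integral estimates over these convex sets therefore do not detect the shape of $\F$. We apply a one-dimensional inequality along rays, once with weight $1$ and once with weight $|x\cdot e|$, and find that the potential grows almost quadratically. Part $i)$ and obliqueness follow at once. Part $ii)$ then comes from a comparison with even solutions of $\det D^2w=1$.

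The outside results we use are the duality theory of \cite{CM}, interior estimates for the Monge--Amp\`ere equation, and linear Schauder estimates. No boundary regularity theorem for optimal maps is needed. There are no centred sections, no uniform density estimate, no limit problem and no blow-up.

\begin{remark}
Several ideas come from earlier work. Inequality \eqref{odeI} is an integrated form of the monotonicity formula of Collins and Tong \cite{CT}; see also Yuan \cite{Y}. Collins and Tong used it to prove global $C^{1,1-\eps}$ and $C^{2,\alpha}$ regularity for complete transport between convex domains. Chen, Li and Wang \cite{CLiW} extended the former to continuous densities, noting that the errors need only be small on average over the scales. They also point out an application to the related problem with two targets. Both papers pass from monotonicity to regularity through homogeneous blow-up limits. Here that step is replaced by the weighted inequality \eqref{odeJ}.

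Estimate \eqref{polar} is a version of Caffarelli's duality between sections \cite{C96}, which we obtain by averaging the gradient. The comparison on reflected sub-level sets in \S\ref{S4} is adapted from \cite{CLW1}, the summation over scales follows Jian and Wang \cite{JW}, and the hodograph argument is that of Kinderlehrer and Nirenberg \cite{KN}.
\end{remark}

Section \ref{S2} states the quoted results and fixes a normalisation. Part $i)$ is proved in \S\ref{S3}, and parts $ii)$ and $iii)$ in \S\ref{S4}.

\section{Preliminaries and notations}\label{S2}

We write $A\approx B$ for $C^{-1}B\le A\le CB$. The following four results are standard.

\smallskip
\noindent\textbf{(P1)} \emph{Duality} \cite{CM}. There are a function $h(x)=(|x|^2-\lambda)/2$, with $\lambda$ constant, and continuous convex functions $u$ on $\overline\Om$ and $v$ on $\overline\Lm$, such that
\begin{equation}\label{dual}
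u=\max\{\vp,h\},\qquad\text{where}\quad \vp(x):=\max_{y\in\overline\Lm}\{x\cdot y-v(y)\},\quad x\in\R^n,
\end{equation}
and likewise with $(u,\Om)$ and $(v,\Lm)$ exchanged. The active regions are $U=\Om\cap\{u>h\}$ and $V=\Lm\cap\{v>h\}$, and $Du$ pushes $f\chi_U$ forward to $g\chi_V$.

\smallskip
\noindent\textbf{(P2)} \emph{Interior regularity} \cite{C90,C92}. The functions $u$ and $v$ are $C^1$ and strictly convex in $U$ and $V$ respectively, and $Du:U\to V$ is a homeomorphism with inverse $Dv$. If $f,g\in C^\alpha$, then $u\in C^{2,\alpha}_{\rm loc}(U)$ and $\det D^2u=f/g(Du)$. As in \cite{CM}, this is Caffarelli's interior theorem for the transport of $f\chi_U+g\chi_{\Lm\setminus V}$ onto $g$, and its counterpart for $v$. It requires only convexity of the domains.

\smallskip
\noindent\textbf{(P3)} \emph{Pogorelov's estimates}; see \cite{F2}. In a bounded convex domain $\D$, the problem $\det D^2w=1$, $w|_{\p\D}=0$ has a unique convex solution $w\in C^\infty(\D)\cap C(\overline\D)$, and $|\min w|\approx|\D|^{2/n}$. Suppose that $\D$ contains a unit ball and has diameter at most $R$. Then each point where $w\le-\theta<0$ is the centre of a ball of radius $c$ in $\D$ on which $\|w\|_{C^4}\le C$. Here $c,C$ depend only on $n,R,\theta$.

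\smallskip
\noindent\textbf{(P4)} \emph{Caffarelli's estimates} \cite{C90}; see \cite{F2}. Let $w$ be a convex solution of $\det D^2w=F\approx1$ in $B_1$, and let $t<t'<1$. Suppose that $w$ is sufficiently close in $L^\infty$ to a quadratic polynomial $P$ with bounded coefficients and $D^2P\approx \mathrm{Id}$. Then $w$ is bounded in $C^{1,\sigma}(B_t)$ for some $\sigma>0$. For each $\sigma\in(0,1)$, it is bounded in $C^{2,\sigma}(B_t)$ in terms of $\|F\|_{C^\sigma(B_{t'})}$.

\smallskip
We also need two facts about a bounded convex domain $S$ and a unit vector $e$. Let $\ell_e(S)$ be the length of the longest chord parallel to $e$, and let $|\pi_eS|$ be the area of the projection of $S$ onto $e^\perp$. Then
\begin{equation}\label{conv}
\ell_e(S)\,|\pi_eS|\le n|S|,\qquad \sup_S|x\cdot e|\le\frac{C(n)}{|S|}\int_S|x\cdot e|\,dx .
\end{equation}
The first holds because the Steiner symmetral of $S$ contains a double cone over $\pi_eS$. The second is clear for ellipsoids and follows in general from John's lemma.

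By \eqref{dual}, the subdifferential of $\vp$ is
\[
\p\vp(x)=\{y\in\overline\Lm:\vp(x)+v(y)=x\cdot y\}.
\]
If $e_0$ is the normal of the separating hyperplane pointing towards $\Lm$, then $\vp-h$ increases in the direction $e_0$ at a rate that is locally uniformly positive in $\Om$. Hence $\F=\Om\cap\{\vp=h\}$, and $\F$ is locally a Lipschitz graph in the direction $e_0$.

The next lemma is essentially in \cite{CM}. The argument for $b)$ is that of \cite[Lemma 3.1, Claim 3]{CL}.

\begin{lemma}\label{loc}
Let $x_0\in\F$, $y_0\in\p\vp(x_0)$ and $L(x)=u(x_0)+y_0\cdot(x-x_0)$. Then

\noindent $a)$ $u>L$ in $\overline\Om\setminus\{x_0\}$;

\noindent $b)$ $v(y_0)>h(y_0)$ and $y_0\in\p\Lm$.
\end{lemma}

\begin{proof}
We have $u\ge L$ and
\begin{equation}\label{ball}
L(x)-h(x)=\tfrac12|x_0-y_0|^2-\tfrac12|x-y_0|^2 .
\end{equation}
Suppose that $u(x)=L(x)$ for some $x\ne x_0$. Then $u=L$ on the segment $[x_0,x]$. The strictly concave function $L-h$ is nonnegative at its ends, so the open segment lies in $U$. This contradicts (P2) and proves $a)$.

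By \eqref{ball}, $x_t=x_0+t(y_0-x_0)\in U$ for small $t>0$. Put $y_t=Du(x_t)\in V$. Monotonicity of $\p\vp$ gives $(y_t-y_0)\cdot(y_0-x_t)\ge0$, and so $|y_t-x_t|\ge|y_0-x_t|$. Since $x_t=Dv(y_t)$,
\[
(v-h)(y_0)\ge(v-h)(y_t)+\tfrac12|y_t-x_t|^2-\tfrac12|y_0-x_t|^2>0 .
\]
If $y_0$ were in $\Lm$, it would thus be in $V$, and $x_0=Dv(y_0)$ would be in $U$.
\end{proof}

\noindent\textbf{Normalisation.} Given $x_0\in\F$ and $y_0\in\p\vp(x_0)$, write $y_0-x_0=d\nu$ with $d>0$ and $|\nu|=1$. Subtract $L$ from $u$, $\vp$ and $h$, and subtract $v(y_0)+x_0\cdot(y-y_0)$ from $v$. Then translate $x_0$ to the origin of the $x$-space and $y_0$ to the origin of the $y$-space. Formula \eqref{dual} is preserved, and now
\begin{equation}\label{norm}
u\ge\vp\ge0,\qquad v\ge0,\qquad u(0)=v(0)=0,\qquad h(x)=\tfrac12|x|^2-d\,x\cdot\nu .
\end{equation}
We work in these coordinates unless we say otherwise.

\section{$C^1$ and $C^{1,\beta}$ regularities}\label{S3}

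Let $\psi=x\cdot Du$ and $\psi^*=y\cdot Dv$, which are defined almost everywhere in $\Om$ and $\Lm$. For $s>0$ put
\begin{align*}
S_s&=\{x\in\Om:u<s\}, & E_s&=\{x\in\Om:\psi<s\}, & G_s&=E_s\cap U,\\
S_s^*&=\{y\in\Lm:v<s\}, & E_s^*&=\{y\in\Lm:\psi^*<s\}.
\end{align*}
The sets $S_s$ and $S_s^*$ are convex. Convexity also gives $u(x)\le\psi(x)\le u(2x)$, and the same for $v$. Hence, up to null sets,
\begin{equation}\label{incl}
\tfrac12S_s\subset E_s\subset S_s,\qquad \tfrac12S_s^*\subset E_s^*\subset S_s^* .
\end{equation}
As $s\to0$, the set $S_s$ shrinks to the origin by Lemma \ref{loc}\,$a)$, and $\overline{S^*_s}$ shrinks to $\{v=0\}=\p\vp(0)$. Lemma \ref{loc}\,$b)$ applies to every point of this compact set, so $S_s^*\subset V$ for small $s$. Since $\psi^*(Du)=\psi$ in $U$, it follows that
\begin{equation}\label{onto}
Du(G_s)=E_s^*\qquad\text{for small } s.
\end{equation}

\subsection{Sub-level sets and differentiability}

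\begin{lemma}\label{sections}
The function $\vp$ is differentiable at every $x_0\in\F$. As $s\to0$,
\begin{gather}
|S_s\setminus U|=o(|S_s|),\label{thin}\\
|x\cdot y|\le Cs\qquad\text{for all } x\in S_s,\ y\in S_s^*,\label{polar}\\
|S_s|\le Cs^{n/2}.\label{vol}
\end{gather}
\end{lemma}

\begin{proof}
Choose $y_0$ to be a point of $\p\vp(x_0)$ farthest from $x_0$. After normalisation,
\begin{equation}\label{far}
\p\vp(0)\subset\overline{B_d(-d\nu)}\subset\{y\cdot\nu\le0\}.
\end{equation}
Therefore $u(t\nu)=\vp(t\nu)=o(t)$ as $t\downarrow0$, which implies $s/\ell_\nu(S_s)\to0$.

In $S_s\setminus U$ we have $0\le h<s$, and $\p_\nu h\le-d/2$ in $S_s$ when $s$ is small. Each line parallel to $\nu$ thus meets $S_s\setminus U$ in a set of length at most $2s/d$. By \eqref{conv},
\[
|S_s\setminus U|\le\frac{2s}d\,|\pi_\nu S_s|\le\frac{2n}{d}\,\frac{s}{\ell_\nu(S_s)}\,|S_s| .
\]
This is \eqref{thin}. Together with \eqref{incl}, \eqref{onto} and the bounds on the densities, it gives
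\[
|S_s|\approx|G_s|\approx|E_s^*|\approx|S_s^*|.
\]

Let $e$ be a unit vector. On each chord of $S_s$, the convex function $u$ has total variation at most $2s$. Using \eqref{conv} for $\frac12S_s^*$, then \eqref{onto}, and then \eqref{conv} for $S_s$, we find
\begin{equation}\label{avg}
\sup_{S_s^*}|y\cdot e|\le\frac C{|S_s^*|}\int_{E_s^*}|y\cdot e|\,dy\le\frac C{|S_s|}\int_{S_s}|\p_eu|\,dx\le\frac{Cs\,|\pi_eS_s|}{|S_s|}\le\frac{Cs}{\ell_e(S_s)} .
\end{equation}
Take $e=\nu$ and let $s\to0$. This shows that $\p\vp(0)\subset\nu^\perp$, so $\p\vp(0)=\{0\}$ by \eqref{far}. Hence $\vp$ is differentiable at $x_0$.

For $x\in S_s\setminus\{0\}$, the choice $e=x/|x|$ has $\ell_e(S_s)\ge|x|$, and \eqref{avg} gives \eqref{polar}. By \eqref{polar}, $S_s^*$ lies in $Cs$ times the polar of the John ellipsoid of $S_s$, the latter translated to the origin. Thus $|S_s||S_s^*|\le Cs^n$, and \eqref{vol} follows.
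\end{proof}

From now on $y_0=D\vp(x_0)$, which depends continuously on $x_0\in\F$. \emph{All constants and all $o(1)$ terms are uniform for $x_0$ in a compact set $K\subset\F$.} For Lemma \ref{sections} this is seen as follows. By continuity, $d$, $\operatorname{dist}(x_0,\p\Om)$ and the difference $v(y_0)-h(y_0)$ of Lemma \ref{loc}\,$b)$ have positive lower bounds on $K$. The normalised functions $u$ and $v$ depend continuously on $x_0$ and vanish only at the origin, so by compactness $S_s$ and $S_s^*$ shrink to the origin uniformly. Finally, $\vp(t\nu)/t\downarrow0$ uniformly by Dini's theorem.

\subsection{Almost quadratic growth}

In this subsection Hessians are pointwise Hessians in the sense of Alexandrov.

\begin{lemma}\label{ray}
Let $w$ be convex and continuous on the closure of a bounded convex domain $\D$, with $0\in\overline\D$ and $w\ge w(0)=0$. Put $\phi=x\cdot Dw$. If $W\ge0$ is continuous and homogeneous of degree $k\ge0$, then
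\[
\int_{\{\phi<s\}}\big(\phi+x\cdot D^2w\,x\big)\,W\,dx\le(n+k)\int_\D(s-\phi)_+W\,dx .
\]
\end{lemma}

\begin{proof}
On almost every ray $x=r\theta$, the function $\phi=r\,\p_rw$ is nondecreasing, and $r\phi'=\phi+x\cdot D^2w\,x$ for almost every $r$. The part of the ray in $\D$ where $\phi<s$ is an interval with endpoints $0$ and $R$. Since $\int_t^R\phi'\,dr\le s-\phi(t)$, Fubini's theorem gives
\[
\int_0^R\phi'(r)\,r^{n+k}\,dr\le(n+k)\int_0^R\big(s-\phi(t)\big)\,t^{n+k-1}\,dt .
\]
Multiply by $W(\theta)$ and integrate over $\theta$.
\end{proof}

\begin{proposition}\label{growth}
For every $\eps>0$ there is $c>0$ such that
\[
u(x)\ge c|x|^{2+\eps}\ \text{ in }\overline\Om,\qquad v(y)\ge c|y|^{2+\eps}\ \text{ in }\overline\Lm .
\]
\end{proposition}

\begin{proof}
Fix a unit vector $e$. The estimates below are uniform in $e$. Set
\[
I(s)=\int_\Om(s-\psi)_+\,dx,\qquad J(s)=\int_\Om(s-\psi)_+|x\cdot e|\,dx,\qquad M(s)=\sup_{S_s}|x\cdot e| .
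\]
Since $\frac14S_s\subset\frac12S_{s/2}\subset E_{s/2}$, \eqref{incl} and \eqref{conv} give
\begin{equation}\label{IJ}
I\approx s|S_s|,\qquad J\approx MI .
\end{equation}
The functions $I$ and $J$ are convex, with $I'=|E_s|$ and $J'=\int_{E_s}|x\cdot e|$ for almost every $s$. By \eqref{thin} and \eqref{IJ}, therefore,
\begin{equation}\label{der}
sI'-I=\int_{G_s}\psi\,dx+o(I),\qquad sJ'-J=\int_{G_s}\psi\,|x\cdot e|\,dx+o(J).
\end{equation}

The maps $Du:U\to V$ and $Dv$ are inverse to each other and preserve null sets. So for almost every $x\in U$, with $y=Du(x)$, the matrices $D^2u(x)$ and $D^2v(y)$ exist and are inverse to each other. Put
\[
a=x\cdot D^2u(x)\,x,\qquad b=y\cdot D^2v(y)\,y,\qquad q=a+b-2\psi .
\]
The Cauchy--Schwarz inequality gives $ab\ge(x\cdot y)^2=\psi^2$, whence
\begin{equation}\label{cs}
q\ge(\psi-a)^2/a\ge0 .
\end{equation}

\emph{Step 1: the weight $1$.} Apply Lemma \ref{ray} with $W=1$ to $u$ in $\Om$, discarding $E_s\setminus U$ on the left. Apply it also to $v$ in $\Lm$, and pull the result back by \eqref{onto}. By continuity of the densities, the Jacobian $f/g(Du)$ is a constant times $1+o(1)$ on $G_s$. We obtain
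\[
\int_{G_s}(\psi+a)\,dx\le nI,\qquad \int_{G_s}(\psi+b)\,dx\le(n+o(1))\,I .
\]
The two integrands add up to $4\psi+q$. With $Q(s):=I^{-1}\int_{G_s}q\,dx$, \eqref{der} yields
\begin{equation}\label{odeI}
\frac{sI'}I\le\frac{n+2}2-\frac Q4+o(1).
\end{equation}

\emph{Step 2: the weight $|x\cdot e|$.} Let $\delta\in(0,1)$. Where $a<\psi$, \eqref{cs} gives $\psi-a\le\sqrt{\psi q}$. Thus, almost everywhere in $U$,
\[
2\psi\le(\psi+a)+\delta\psi+q/\delta .
\]
Multiply by $|x\cdot e|$, integrate over $G_s$, and apply Lemma \ref{ray} to $u$ with $W=|x\cdot e|$:
\[
2\int_{G_s}\psi\,|x\cdot e|\,dx\le(n+1)J+M\big(\delta s|S_s|+QI/\delta\big).
\]
By \eqref{IJ} and \eqref{der}, there is $C_0$ independent of $\delta$ such that
\begin{equation}\label{odeJ}
\frac{sJ'}J\le\frac{n+3}2+C_0\delta+\frac{C_0}{\delta}\,Q+o(1).
\end{equation}

\emph{Step 3: eliminating $Q$.} Let $N=4C_0/\delta$, and add $N$ times \eqref{odeI} to \eqref{odeJ}. For almost every $s$ below some $s_\delta>0$,
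\[
s\,\frac{d}{ds}\log\big(JI^N\big)\le\kappa:=(N+1)\frac{n+2}2+\frac12+\eta,\qquad\text{where }\eta:=2C_0\delta .
\]
As $u$ is Lipschitz, $S_{s_\delta}$ contains a ball of radius $cs_\delta$, so $JI^N$ has a uniform positive lower bound at $s_\delta$. Integration gives $JI^N\ge cs^\kappa$ for $s\le s_\delta$. On the other hand, $JI^N\le CMs^{(N+1)(n+2)/2}$ by \eqref{IJ} and \eqref{vol}. Hence
\[
\sup_{S_s}|x\cdot e|\ge cs^{\frac12+\eta}\qquad\text{for every unit vector } e .
\]

By \eqref{polar}, this gives $|y|\le Cs^{\frac12-\eta}$ in $S_s^*$. Since $0\in S_s$, it also shows that every axis of the John ellipsoid of $S_s$ has length at least $cs^{\frac12+\eta}$. Then \eqref{vol} gives $|x|\le Cs^{\frac12-(n-1)\eta}$ in $S_s$. As $\eta$ is arbitrarily small and the domains are bounded, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part $i)$]
If $x\in\R^n$ and $y\in\p\vp(x)$, then
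\[
c|y|^{2+\eps}\le v(y)\le\vp(x)+v(y)=x\cdot y,
\]
so $|y|\le C|x|^{1/(1+\eps)}$. In the original coordinates this says that, for every $\beta\in(0,1)$,
\begin{equation}\label{holder}
|y-D\vp(x_0)|\le C|x-x_0|^\beta\qquad\text{for } x_0\in K,\ x\in\R^n,\ y\in\p\vp(x).
\end{equation}
The function $\vp-h$ vanishes on the Lipschitz graph $\F$ and is differentiable at each of its points, with $\p_{e_0}(\vp-h)>0$. So the graph is differentiable everywhere, with inner normal
\begin{equation}\label{normal}
\nu(x)=\frac{D\vp(x)-x}{|D\vp(x)-x|}.
\end{equation}
By \eqref{holder}, this normal is locally $C^\beta$.
\end{proof}

\section{Higher order regularities}\label{S4}

We now assume the hypotheses of part $ii)$. Fix $\beta\in(\alpha,1)$ with $\beta(1+\beta)\ge1+\alpha$. Let $\nu^*$ be the inner unit normal of $\Lm$ at $y_0$.

\subsection{Obliqueness}

\begin{lemma}\label{oblique}
Let $0<\eps<\beta$. Then $\vp(x)\ge c|x|^{2+\eps}$ for all small $x$ with $x\cdot\nu\ge0$. Moreover $\nu\cdot\nu^*\ge c$.
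\end{lemma}

\begin{proof}
For such $x\neq0$, the point $x^+=x+\frac2d|x|^2\nu$ has $h(x^+)<0$ by \eqref{norm}. So $\vp(x^+)=u(x^+)$. Proposition \ref{growth} and \eqref{holder} give
\[
\vp(x)\ge u(x^+)-C|x|^{2+\beta}\ge c|x|^{2+\eps}.
\]
Since $\Lm\subset\{y\cdot\nu^*>0\}$, formula \eqref{dual} shows that $\vp(-t\nu^*)=0$ for all $t>0$. The vector $-\nu^*$ therefore cannot lie in $\{x\cdot\nu\ge0\}$, that is, $\nu\cdot\nu^*>0$. Both normals are continuous in $x_0$, so the bound is uniform on $K$.
\end{proof}

Choose a matrix $A$ that maps $e_n^\perp$ onto $\nu^\perp$, maps $e_n$ to a positive multiple of $\nu^*$, and satisfies $(\det A)^2=g(y_0)/f(x_0)$. By Lemma \ref{oblique} we can take $\|A\|+\|A^{-1}\|\le C$. Use $A^{-1}x$ and $A^Ty$ as new variables, still called $x=(x',x_n)$ and $y$. Then
\begin{gather}
\Lm\subset\{y_n>0\},\qquad y_n\le C|y|^{1+\alpha}\ \text{ on }\p\Lm,\label{target}\\
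|\det D^2u-1|\le C\big(|x|^\alpha+|Du|^\alpha\big)\ \text{ in }U,\label{eq}\\
\vp-h=c_0x_n+O(|x|^{1+\beta})\ \text{ near }0,\qquad c_0\approx1.\label{flat}
\end{gather}
By \eqref{target}, $\vp$ is nondecreasing in $x_n$. Hence the even reflection
\[
\tilde u(x):=\vp(x',|x_n|)
\]
is convex, and $0\le\vp\le\tilde u$. By Lemma \ref{oblique} and \eqref{holder}, for every small $\eps>0$,
\begin{equation}\label{H}
C^{-1}|x|^{2+\eps}\le\tilde u(x)\le C|x|^{2-\eps}\qquad\text{near }0 .
\end{equation}
The next two lemmas will be used twice: first with $\eps>0$, and then with $\eps=0$. In both we assume that \eqref{H} holds for a given $\eps\in[0,\alpha/10]$, and we define $\alpha'$ by
\[
2+\alpha'=(2+\alpha-2\eps)\,\frac{2-\eps}{2+\eps}.
\]
Thus $0<\alpha'\le\alpha$, with $\alpha'=\alpha$ when $\eps=0$.

\subsection{Comparison with even solutions}

\begin{lemma}\label{compare}
For small $s$ there is a convex domain $\D_s$, with $\{\tilde u<s/2\}\subset\D_s\subset\{\tilde u<s\}$, in which the convex solution of $\det D^2w=1$, $w|_{\p\D_s}=s$ satisfies
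\[
|w-\tilde u|\le Cs^{(2+\alpha')/(2-\eps)}=o(s).
\]
\end{lemma}

\begin{proof}
Let $r=C_1s^{1/(2+\eps)}$, with $C_1$ so large that $\{\tilde u<s\}\subset B_r$. The asserted bound is comparable to $r^{2+\alpha-2\eps}$, which is $o(s)$ because $3\eps<\alpha$. By \eqref{H} and convexity, the slopes of $\vp$ in $B_{3r}$ are at most $Cr^{1-\eps}$.

Let $\tau=C_2r^{1+\beta}$ with $C_2$ large, and let $|x'|\le r$. By \eqref{flat}, $(x',t)\in U$ for $\tau\le t\le2r$, while $(x',-\tau)\notin U$. So there is a point $z\in\F$ within distance $2\tau$ of $(x',\tau)$. As $D\vp(z)\in\p\Lm$, \eqref{target} and the estimate \eqref{holder} at $z$ give
\[
0<u_n(x',\tau)\le C|D\vp(z)|^{1+\alpha}+C\tau^\beta\le Cr^{1+\alpha-2\eps}.
\]

Define the even convex function $\hat u(x)=\vp(x',|x_n|+\tau)$, and put $\D_s=\{\hat u<s\}$. In $B_r$,
\[
0\le\hat u-\tilde u\le C\tau r^{1-\eps}\le Cr^{2+\alpha-2\eps},
\]
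which gives the stated inclusions. In $\D^+=\D_s\cap\{x_n\ge0\}$, the function $\hat u(x)=u(x+\tau e_n)$ is $C^2$. With $\delta=C_3r^{\alpha-2\eps}$ and $C_3$ large, \eqref{eq} and the bound on $u_n$ give
\[
|\det D^2\hat u-1|<\delta\ \text{ in }\D^+,\qquad 0<\hat u_n<\delta r\ \text{ on }\D^+\cap\{x_n=0\}.
\]
By uniqueness $w$ is even in $x_n$, so $w_n=0$ on $\{x_n=0\}$. Consider on $\overline{\D^+}$ the two functions
\begin{align*}
\Phi_1&=(1+\delta)(w-s)+\delta r(x_n-r)-(\hat u-s),\\
\Phi_2&=(\hat u-s)-(1-\delta)(w-s).
\end{align*}
An interior maximum of $\Phi_1$ would give $\det D^2\hat u\ge(1+\delta)^n$, and one of $\Phi_2$ would give $\det D^2\hat u\le(1-\delta)^n$. Both are impossible. On $\D^+\cap\{x_n=0\}$ both functions have positive $x_n$-derivative. Their maxima are therefore attained on $\p\D_s$, and so $\Phi_1,\Phi_2\le0$.

From $\Phi_2\le0$ we get $0\le s-w\le2s$. The two inequalities then give
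\[
|w-\hat u|\le2\delta s+\delta r^2\le Cr^{2+\alpha-2\eps}
\]
in $\D^+$, and by evenness in all of $\D_s$.
\end{proof}

\begin{lemma}\label{expand}
There is a quadratic form $P$ with $\det D^2P=1$ and $D^2P\approx\mathrm{Id}$ such that $|\tilde u-P|\le C|x|^{2+\alpha'}$ near $0$.
\end{lemma}

\begin{proof}
Let $k_0$ be large. For $k\ge k_0$, let $\D_k$ and $w_k$ be given by Lemma \ref{compare} with $s=s_k=4^{-k}$. Put $\rho_k=cs_k^{1/(2-\eps)}$, with $c$ so small that $\tilde u<s_k/8$ in $B_{\rho_k}$. Then $B_{\rho_k}\subset\D_{k+1}\subset\D_k$, and
\begin{equation}\label{c0}
|w_k-\tilde u|\le C\rho_k^{2+\alpha'}=o(s_k)\qquad\text{in }\D_k .
\end{equation}
In particular $s_k-\min w_k\approx s_k$, so $|\D_k|\approx s_k^{n/2}$ by (P3).

Let $T$ be a linear map taking $B_1$ to a translate of the John ellipsoid of $\D_{k+1}$. Then $\|T^{-1}\|\le n/\rho_k$ and $|\det T|^{2/n}\approx s_k$. For $j=k,k+1$, the convex set $T^{-1}\D_j$ contains a unit ball and has bounded volume, hence bounded diameter. The functions
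\[
\xi\mapsto|\det T|^{-2/n}\big(w_j(T\xi)-s_j\big),\qquad j=k,k+1,
\]
solve the problem in (P3) on these sets, and by \eqref{c0} they are at most $-c$ on $T^{-1}B_{\rho_k}$. They are thus bounded in $C^4$ on a ball of fixed radius about each point of $T^{-1}B_{\rho_k}$. On such a ball, $(w_{k+1}-w_k)(T\xi)$ solves a homogeneous, uniformly elliptic linear equation with coefficients bounded in $C^2$. Schauder estimates and \eqref{c0} give
\begin{equation}\label{ck}
|D^i(w_{k+1}-w_k)|\le C\rho_k^{2+\alpha'-i}\qquad\text{in }B_{\rho_k},\quad 0\le i\le3 .
\end{equation}

The function $w_{k_0}$ is bounded in $C^3(B_{\rho_{k_0}})$, and $\rho_k$ is a geometric sequence. Summing \eqref{ck} with $i=3$ gives $|D^3w_k|\le C\rho_k^{\alpha'-1}$ in $B_{\rho_k}$. So the second order Taylor polynomial $P_k$ of $w_k$ at $0$ satisfies $|w_k-P_k|\le C\rho_k^{2+\alpha'}$ in $B_{\rho_k}$. Summing \eqref{ck} at the origin with $i\le2$ shows that $P_k$ converges to a polynomial $P$ with bounded coefficients, and that $|P_k-P|\le C\rho_k^{2+\alpha'}$ in $B_{\rho_k}$. With \eqref{c0}, this gives $|\tilde u-P|\le C|x|^{2+\alpha'}$.

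By \eqref{H}, $P$ has no constant or linear term. Its Hessian is bounded, nonnegative and has determinant $1$, so $D^2P\approx\mathrm{Id}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, parts $ii)$ and $iii)$}

\subsubsection{$C^{2,\alpha}$ regularity}
Lemma \ref{expand} with a small $\eps>0$ shows that $\tilde u\approx|x|^2$ near $0$. This is \eqref{H} with $\eps=0$. A second application of the lemma gives $|\tilde u-P|\le C|x|^{2+\alpha}$.

In $U\cap\{x_n\ge0\}$ we have $u=\tilde u$. In $U\cap\{x_n<0\}$ near $0$, \eqref{flat} gives $|x_n|\le C|x|^{1+\beta}$, and the slopes of $\vp$ are $O(|x|)$, so $|u-\tilde u|\le C|x|^{2+\beta}$.

Return to the original coordinates. For each $z\in\F$ we have found a quadratic polynomial $P_z$, with $D^2P_z\approx\mathrm{Id}$ and $\det D^2P_z=f(z)/g(D\vp(z))$, such that
\begin{equation}\label{point}
|u(x)-P_z(x)|\le C|x-z|^{2+\alpha}\qquad\text{for }x\in U\text{ near }z.
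\end{equation}
The constants are locally uniform in $z$.

It remains to combine \eqref{point} with interior estimates. Let $x\in U$ be close to $K$, let $z$ be a nearest point of $\F$, and put $\rho=|x-z|$. Let $L_z$ be the tangent affine function of $P_z$ at $z$. For $\xi\in B_1$, set
\[
\bar u(\xi)=\rho^{-2}(u-L_z)(x+\rho\xi),\qquad \bar P(\xi)=\rho^{-2}(P_z-L_z)(x+\rho\xi).
\]
Then
\[
|\bar u-\bar P|\le C\rho^\alpha,\qquad \det D^2\bar u=\frac{f(x+\rho\xi)}{g\big(D\vp(z)+\rho D\bar u\big)} .
\]
Three applications of (P4), on decreasing balls, bound $\bar u$ in $C^{1,\sigma}$, then in $C^{2,\alpha\sigma}$, and then in $C^{2,\alpha}(B_{3/4})$. Consequently $\det D^2\bar u-\det D^2\bar P$ is $O(\rho^\alpha)$ in $C^\alpha(B_{3/4})$. Reading this as a linear equation for $\bar u-\bar P$, we get $\|\bar u-\bar P\|_{C^{2,\alpha}(B_{1/2})}\le C\rho^\alpha$ from Schauder estimates. That is,
\[
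|D^2u(x)-D^2P_z|\le C\rho^\alpha,\qquad [D^2u]_{C^\alpha(B_{\rho/2}(x))}\le C .
\]

Now $U$ is locally a Lipschitz epigraph in the direction $e_0$. Given $x_1,x_2\in U$ near $K$ at small distance $t$, the two points $x_i+Cte_0$ lie in one of the balls $B_{\rho/2}(x)$. Each is joined to $x_i$ by a chain of such balls with geometrically increasing radii. Summing along the chains gives $|D^2u(x_1)-D^2u(x_2)|\le Ct^\alpha$. So $u$ is $C^{2,\alpha}$ up to $\F$. The normal \eqref{normal} is then the restriction of a $C^{1,\alpha}$ vector field, and $\F$ is $C^{2,\alpha}$. \qed

\subsubsection{$C^\infty$ regularity}
Rotate the original coordinates so that $\nu(x_0)=e_n$, and let $\zeta=u-h$. Near $x_0$, the map $\xi=(x',\zeta(x))$ is a $C^{2,\alpha}$ diffeomorphism of $\overline U$ onto a relatively open subset of $\{\xi_n\ge0\}$. Write its inverse as $x=(\xi',\Psi(\xi))$. Then $\F$ is the graph of $\Psi(\cdot,0)$, and
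\[
D\zeta=\frac{(-D'\Psi,1)}{\Psi_n},\qquad D^2\zeta=-\frac1{\Psi_n}\,B^TD^2\Psi\,B,
\]
where the invertible matrix $B=\p\xi/\p x$ is a smooth function of $D\Psi$. The equation
\[
\det(\mathrm{Id}+D^2\zeta)=f(x)/g(x+D\zeta)
\]
thus becomes a smooth elliptic equation for $\Psi$.

Let $\omega$ be a smooth defining function of $\Lm$. By Lemma \ref{loc}\,$b)$, $\Psi$ satisfies the boundary condition
\[
\omega(x+D\zeta)=0\qquad\text{on }\{\xi_n=0\}.
\]
The derivative of the left side with respect to $\Psi_n$ is $-D\omega\cdot D\zeta/\Psi_n$. This is a nonzero multiple of $\nu\cdot\nu^*$, so the condition is oblique by Lemma \ref{oblique}.

Tangential difference quotients of $\Psi$ therefore solve linear oblique derivative problems. Their coefficients and data are bounded in $C^\alpha$ for the equation and in $C^{1,\alpha}$ for the boundary condition. The Schauder estimates of \cite[\S6.7]{GT} give $D'\Psi\in C^{2,\alpha}$, and solving the equation for $\Psi_{nn}$ gives $\Psi\in C^{3,\alpha}$. Repeating the argument shows that $\Psi$, and hence $\F$, is $C^\infty$. \qed

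\end{document}
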